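\documentclass{article}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\Sp}{\mathrm{Sp}_{\mathrm{alg}}}
\newcommand{\Const}{\mathrm{Const}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}

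\begin{document}

\title{Constant Subvarieties and the Strong Geometric Bombieri--Lang Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Lang's conjecture on rational points has a weak form and a strong form \cite{Lang91}. The weak form says that the rational points of a variety of general type over a number field are not Zariski dense. The strong form asks for a single proper closed subset outside which there are finitely many points over \emph{every} finite extension of the ground field.

Over a function field, subvarieties coming from the field of constants are an additional source of rational points. Xie and Yuan \cite[Conj.~1.1]{XY} gave a precise conjecture which accounts for them over a fixed function field $K$. For subvarieties of abelian varieties it goes back to Raynaud, Buium and Hrushovski \cite{Ray,Bui,Hru}. For varieties finite over abelian varieties, Xie and Yuan proved the hyperbolic case \cite{XY} and the case of trivial trace \cite{XY2}, and Gao \cite{Gao} proved the general case; see the survey \cite{Xie}. Gao \cite{Gao2} has since obtained gcd and $abc$ inequalities on abelian varieties. Guo, Hou and Xie \cite{GHX,GHX2} report that proofs of the Bombieri--Lang conjecture in all dimensions have been announced by Alp\"oge and a collaborator and by OpenAI, the latter together with a geometric height inequality. We know these announcements only through that report, and we do not use them.

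These results leave open the strong form over function fields. A height inequality confines the points over one field $K'$ to finitely many constant subvarieties. As $K'$ grows, new constant subvarieties can appear, and the inequality does not bound their degrees. Their union might therefore be dense without any algebraic family being responsible.

In this paper we settle the strong form for all varieties of maximal Albanese dimension. The main step is a bound, independent of the field of definition, for the degrees of the maximal constant subvarieties. We also show that no such bound exists for a certain hyperbolic threefold. For arbitrary varieties of general type we do not prove the strong form.

\subsection{The strong geometric Bombieri--Lang conjecture}

Let $k$ be an algebraically closed field of characteristic $0$, let $K\neq k$ be a finitely generated extension, and let $\Omega$ be an algebraic closure of $K$. Let $X$ be a geometrically integral projective variety over $K$. We call $X$ \emph{pseudo-Mordellic} if there is a proper closed subset $E\subset X_\Omega$ such that $X(K')\setminus E$ is finite for every finite extension $K'/K$.

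A \emph{constant curve} on $X$ is the image of a non-constant morphism $C_\Omega\to X_\Omega$, where $C$ is a smooth projective curve over $k$, of any genus. Write $\Const(X)\subset X_\Omega$ for the Zariski closure of the union of the constant curves. Write $\Sp(X)\subset X_\Omega$ for the Zariski closure of the union of the images of non-constant rational maps from abelian varieties over $\Omega$.

A \emph{family of constant curves} on $X$ is a morphism
$$\Psi:\mathcal C\times_P Y\longrightarrow X_\Omega$$
which is non-constant on every fiber over $Y$. Here $\mathcal C\to P$ is a smooth projective family of connected curves over a $k$-variety $P$, and $Y$ is an $\Omega$-variety with a dominant morphism to $P_\Omega$. The points of $Y$ above $P(k)$ are dense, so the image of $\Psi$ lies in $\Const(X)$. We say that $X$ is \emph{covered by constant curves} if some such $\Psi$ is dominant. This property is birationally invariant, since we may shrink $Y$.

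We take the following as the function field version of Lang's strong conjecture. Conjectures 2.15 and 2.16 of \cite{XY} are its counterparts over a fixed field.

\begin{conj}[Strong geometric Bombieri--Lang]\label{conj}
The variety $X$ is pseudo-Mordellic if and only if it is of general type and is not covered by constant curves.
\end{conj}

The weak and strong forms really differ over function fields.

\begin{example}
Let $A_0$ be an abelian surface over $k$ and $L$ a very ample line bundle on it. Take general sections $\theta_0,\theta_1$ of $L^2$, and let $X$ be the double cover $w^2=\theta_0-s\theta_1$ over $K=k(s)$. It is of general type. It is not birationally constant over $\Omega$, because its branch curve is not a translate of a curve defined over $k$. By Theorem \ref{known} below, no set $X(K')$ is dense. But for general $c\in k$, the curve of $X$ above $\{\theta_0=c\theta_1\}$ becomes constant over $K(\sqrt{c-s})$. So $X$ is not pseudo-Mordellic.
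\end{example}

\subsection{Main results}

\subsubsection*{Covers of abelian varieties}

\begin{thm}\label{main}
Assume that $X$ has a rational map to an abelian variety over $K$ which is generically finite onto its image. Then Conjecture \ref{conj} holds for $X$.
\end{thm}

Behind this is a description of all the constant points. A \emph{constant subvariety} is a closed subvariety $Z\subset X_\Omega$ together with an isomorphism between its normalization and $T_\Omega$, for some projective $k$-variety $T$. Its \emph{constant points} are the images of the points of $T(k)$.

\begin{thm}\label{bounded}
Assume that $X$ has a finite morphism to an abelian variety over $K$, and fix a projective embedding of $X$. There is an integer $\delta$ with the following properties.
\begin{enumerate}[(1)]
\item For every projective $k$-variety $T$ and every morphism $\varphi:T_\Omega\to X_\Omega$, the set $\varphi(T(k))$ consists of constant points of one constant subvariety of degree at most $\delta$.
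\item $\Const(X)$ is the closure of the union of the images of finitely many families of constant curves.
\item For every finite extension $K'/K$, the set $X(K')\setminus\Sp(X)$ consists of constant points of finitely many constant subvarieties of degree at most $\delta$.
\item $\Sp(X)\cup\Const(X)$ is the smallest closed subset $E\subset X_\Omega$ such that $X(K')\setminus E$ is finite for all finite extensions $K'/K$.
\end{enumerate}
\end{thm}

Parts (1) and (2) use no Diophantine theorem. Parts (3) and (4) use the theorem of Xie--Yuan and Gao. For subvarieties of abelian varieties, (1) follows easily from B\'ezout's theorem. The difficulty comes from ramification along a divisor which is not constant.

Here is a concrete case in which the exceptional set is empty, although the abelian variety is constant.

\begin{cor}\label{double}
Let $A_0$ be an abelian variety of dimension $n\geq1$ over $k$, and let $L=H^{n+1}$ with $H$ very ample. There is an integer $\Delta=\Delta(A_0,L)$ with the following property, for every $K$. If no nonzero homogeneous polynomial over $k$ of degree at most $\Delta$ vanishes at $\theta\in H^0(A_0,L^2)\otimes_kK$, then the double cover $w^2=\theta$ has finitely many points over every finite extension of $K$.
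\end{cor}

\subsubsection*{Finite covers in general}

Theorem \ref{bounded} comes from a statement about arbitrary projective varieties. Let now $k\subset\Omega$ be any algebraically closed fields of characteristic $0$, and let $\pi:X\to\PP^N_\Omega$ be a finite morphism. Call a closed subvariety $Z\subset X$ \emph{$\pi$-constant} if there are a projective $k$-variety $T$ and a surjective morphism $\varphi:T_\Omega\to Z$ such that $\pi\circ\varphi$ is defined over $k$.

\begin{thm}\label{general}
For all $N,d_0\geq1$ there is an integer $\delta(N,d_0)$, independent of $k$ and $\Omega$, with the following property. Let $X\subset(\PP^N\times\PP^N)_\Omega$ be a closed subset of degree at most $d_0$ on which the first projection $\pi$ is finite. Then every $\pi$-constant subvariety of $X$ is contained in a $\pi$-constant subvariety of $X$ of degree at most $\delta(N,d_0)$.
\end{thm}

\subsubsection*{A hyperbolic counterexample}

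\begin{thm}\label{counter}
There is a smooth projective Kobayashi hyperbolic threefold $Y$ over $k=\CC$ such that Theorem \ref{bounded}(1) fails for $X=Y_{\CC(t)}$, whatever the value of $\delta$.
\end{thm}

On a hyperbolic projective manifold, the degree of a curve is bounded linearly by its genus \cite{Dem}. Thus Theorem \ref{bounded}(1) is not a formal consequence of a linear height inequality. The threefold does not contradict Conjecture \ref{conj}, since it is constant.

\subsection{Ideas of proofs}

\subsubsection*{Reduction to one cover}

If Theorem \ref{general} fails, a limiting argument produces a cover of $U\times\Af^r$, for some $k$-variety $U$, whose branch divisor $\theta(x,s)=0$ depends on $x\in U$. It also produces a curve $C\to U$ over $k$ and a point $b\in\Omega^r$. Both avoid all $k$-hypersurfaces of any prescribed degree, and yet the cover has a section over $C_\Omega\times\{b\}$. We rule this out by estimating in two ways the number of multiple zeros of $\theta(\cdot,b)$ on $C_\Omega$. Neither estimate involves the genus of $C$ or the field of definition of the section.

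\subsubsection*{The upper bound}

A derivation of $\Omega/k$ lowers by exactly one the order of a zero which it moves. So the multiple zeros lie over a subset of codimension two, and an auxiliary polynomial shows that there are few of them (Proposition \ref{upper}). Turning tangency into a condition of codimension two by differentiation is a known device; see Corvaja--Zannier \cite{CZ} and Yamanoi \cite{Yam}. Gao's proof \cite{Gao} also compares two counts of tangencies. Here we differentiate the coefficients and leave the curve fixed, which removes the genus from the estimate.

\subsubsection*{The lower bound}

Expand the section as a power series in $s_1-b_1$ with coefficients in $\Omega(C)$. Its radius of convergence is at least $1$ at every place of $C_\Omega$ other than the multiple zeros. We prove that an algebraic power series with so little loss of convergence has branch points of small height, on \emph{all} sheets of its Riemann surface (Proposition \ref{lower}). The estimate of the radii is the tame case of a principle of Dwork--Robba \cite{DR}. The height bound uses nefness of the relative dualizing sheaf and the Hodge index theorem, in the manner of Arakelov and Szpiro \cite{Szp}.

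For the limiting argument we use ultraproducts. Fuchs, Mantova and Zannier \cite{FMZ} used nonstandard methods for a uniform Bertini theorem on covers of tori, which is similar in spirit to Theorem \ref{general}.

\subsection{Notation and terminology}

A variety is integral. The degree of a closed subset of projective space is the sum of the degrees of its irreducible components. On $\PP^N\times\PP^N$ we use the Segre embedding.

In \S\ref{sec ineq} and \S\ref{sec covers}, $k\subset\Omega$ are arbitrary algebraically closed fields of characteristic $0$. For a $k$-variety $M$, we write $\Omega(M)$ for the function field of $M_\Omega$. The field $k(M)$ is algebraically closed in $\Omega(M)$. A $k$-derivation of $\Omega$ acts coefficientwise on every space $W\otimes_k\Omega$. The elements of $\Omega$ killed by all $k$-derivations are those of $k$.

Let $C$ be a smooth projective curve over $\Omega$. If $\xi$ is a rational function on a finite cover $C'$ of $C$, its height is $h(\xi)=\deg(\xi:C'\to\PP^1)/[C':C]$.

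We use Abhyankar's lemma in the following form \cite[XIII, \S5]{SGA1}: a finite \'etale algebra over $\Omega[[t,u]][1/t]$ is a product of algebras $\Omega[[t^{1/a},u]][1/t]$.

\section{Two inequalities over a function field}\label{sec ineq}

This section proves the two estimates described above and then compares them.

\subsection{Multiple zeros of a moving hyperplane}

\begin{pro}\label{upper}
Let $Y\subset\PP^\ell_k$ be a closed subvariety of dimension $y\geq1$ and degree $D$. Let $\lambda$ be a linear form whose $\ell+1$ coefficients lie in $\Omega$ and are linearly independent over $k$. Assume that the scheme $Y_\Omega\cap\{\lambda=0\}$ is generically reduced. Let $n,q$ be positive integers with
$$qD\,y!<(n+1)^2.$$
Let $\gamma:C\to Y$ be a $k$-morphism from a smooth projective curve, such that every form of degree $n$ vanishing on $\gamma(C)$ vanishes on $Y$. For $v\in C(\Omega)$ put $\mu_v=\ord_v(\gamma^*\lambda)$. Then $\mu_v=0$ for $v\in C(k)$, and
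$$\sum_{\mu_v\geq2}\mu_v\leq\frac{\ell n}{q}\deg\gamma^*\CO(1).$$
\end{pro}

\begin{proof}
The hyperplane $\{\lambda=0\}$ has no $k$-point, which gives the first assertion. Let $R$ be the homogeneous coordinate ring of $Y$, and write $R_\Omega=R\otimes_k\Omega$.

We first choose a derivation. Let $\mathfrak p\subset R_\Omega$ be the prime ideal of a component of the hyperplane section. By assumption $\lambda$ generates the maximal ideal of $(R_\Omega)_{\mathfrak p}$. Hence $\partial\lambda\in\mathfrak p$ implies $\partial\mathfrak p\subset\mathfrak p$, for any $k$-derivation $\partial$ of $\Omega$. If this held for all $\partial$, each graded piece of $\mathfrak p$ would be defined over $k$, as one sees from its reduced echelon basis. The component would then have a $k$-point, which is impossible. So the derivations with $\partial\lambda\in\mathfrak p$ form a proper $\Omega$-subspace.

Next fix $\tau\in k(C)\setminus k$. At a zero $v$ of $\gamma^*\lambda$ we have $\tau(v)\in\Omega\setminus k$, and $\tau-\tau(v)$ is a uniformizer. The derivations killing $\tau(v)$ also form a proper subspace. Choose $\partial$ outside all of these finitely many subspaces. It has two properties.
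\begin{enumerate}[(a)]
\item The set $\Sigma=Y_\Omega\cap\{\lambda=\partial\lambda=0\}$ has dimension at most $y-2$. Its degree is at most $D$, by B\'ezout's theorem.
\item Let $v$ be a zero of $\gamma^*\lambda$, and let $G\in R_\Omega$ be homogeneous with $0<\ord_v(\gamma^*G)<\infty$. Then $\ord_v(\gamma^*\partial G)=\ord_v(\gamma^*G)-1$.
\end{enumerate}
For (b), use a local trivialization defined over $k$. The derivation preserves the local ring at $v$ and sends $\tau-\tau(v)$ to a unit.

By (b), the linear forms $\lambda,\partial\lambda,\dots,\partial^{\mu_v}\lambda$ have distinct orders at $v$. They are therefore independent, and $\mu_v\leq\ell$. Also $\mu_v\geq2$ implies $\gamma(v)\in\Sigma$. If $y=1$, then $\Sigma$ is empty and we are done.

Let $y\geq2$, and let $I\subset R_n\otimes_k\Omega$ be the subspace of forms vanishing on $\Sigma$. The standard bounds for Hilbert functions (see \cite{Cha} for the upper one) give
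$$\operatorname{codim}I\leq D(n+1)^{y-2},\qquad \dim R_n\geq\binom{n+y}{y}\geq\frac{(n+1)^y}{y!}.$$
Put $I_j=\{G: G,\partial G,\dots,\partial^jG\in I\}$. By the Leibniz rule, $I_j$ is an $\Omega$-subspace, and $G\mapsto\partial^jG\bmod I$ is $\Omega$-linear on $I_{j-1}$ with kernel $I_j$. Hence
$$\operatorname{codim}I_{q-1}\leq qD(n+1)^{y-2}<\dim R_n.$$
Take $0\neq G\in I_{q-1}$. Pull-back by $\gamma$ is injective on $R_n$, hence on $R_n\otimes_k\Omega$, so $\gamma^*G\neq0$. By (b), $\gamma^*G$ has order at least $q$ at every $v$ with $\mu_v\geq2$. There are thus at most $(n/q)\deg\gamma^*\CO(1)$ such points, and each has $\mu_v\leq\ell$.
\end{proof}

\subsection{Heights of branch points}

Let $C$ be a smooth projective curve over $\Omega$, and put $F=\Omega(C)$. Let $\Gamma$ be a smooth, projective, geometrically connected curve of genus $g$ over $F$. Let $z:\Gamma\to\PP^1_F$ be a morphism of degree $e\geq1$, and put $\Gamma^\circ=z^{-1}(\Af^1_F)$. Let $\sigma\in\Gamma(F)$ be a simple zero of $z$.

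For $v\in C(\Omega)$ with uniformizer $t$ and an integer $r\geq0$, make $\Omega[[t,u]][1/t]$ an $F[z]$-algebra by $z=t^ru$. We call $r$ \emph{admissible at $v$} if the pull-back of $\Gamma^\circ\to\Af^1_F$ to this ring has a section which restricts to $\sigma$ at $u=0$. Informally, the branch of $z^{-1}$ through $\sigma$ converges on the disc $|z|_v<|t|_v^r$.

\begin{pro}\label{lower}
For each $v$ let $r_v$ be admissible at $v$, with $r_v=0$ for all but finitely many $v$. Then
$$\sum_\xi h(\xi)\leq(2g-2+3e)^2\sum_vr_v,$$
where $\xi$ runs over the branch points of $z$ in $\Af^1(\ol F)$.
\end{pro}

\begin{proof}
Put $\rho=\sum_vr_v$. Under a finite base change of $C$, admissibility is preserved if $r_v$ is multiplied by the ramification index. Both sides of the inequality are then multiplied by the degree of the base change. So we may assume that all ramification points and all points above $0,1,\infty$ are $F$-rational. Call the latter the \emph{marked points}. Their number $p$ satisfies $3\leq p\leq3e$, and $\sigma$ is one of them.

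\medskip\noindent\emph{Step 1: a model on which $\sigma^2=-\rho$.}
Let $\mathcal P\to C$ be the ruled surface with fiber coordinate $u=z/t^{r_v}$ near each $v$. Its zero section has self-intersection $-\rho$. Let $\CN$ be the normalization of $\mathcal P$ in $F(\Gamma)$. We use the same letter for an $F$-point and its closure in a model.

The pull-back of $\CN$ to the completed local ring $\Omega[[t,u]]$ of $\mathcal P$ is finite and normal. The section given by admissibility singles out a component which is birational, and hence isomorphic, to $\Spec\Omega[[t,u]]$. This component contains the germ of $\sigma$. Thus $\CN\to\mathcal P$ is \'etale along $\sigma$. In particular $\sigma^2=-\rho$. Near $\sigma$, the map $\CN\to C$ is smooth, $z$ is regular, and there is no other marked section.

Now apply semistable reduction. First resolve the singularities of $\CN$ and the indeterminacies of $z$, separate the marked sections, and make the fibers normal crossing. Then take a base change which kills the multiplicities of the fibers, normalize, and resolve minimally. Apart from the base change, none of this alters a neighborhood of $\sigma$. We obtain a smooth projective surface $\CW\to C$ with reduced nodal fibers and disjoint marked sections, on which $z$ is a morphism to $\PP^1_\Omega$ and $\sigma^2=-\rho$.

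\medskip\noindent\emph{Step 2: an upper bound.}
Let $\nu:\CW\to\CS$ be the contraction to the stable $p$-pointed model. Let $\Sigma\subset\CS$ be the sum of the marked sections, and put $\CK=\nu^*\omega_{\CS/C}(\Sigma)$. For every family of stable pointed curves over a projective curve, $\omega_{\CS/C}(\Sigma)$ is nef \cite[Thm.~0.4]{Keel}. So $\CK$ is nef. Its degree on a fiber is $m=2g-2+p>0$.

The section $\bar\sigma=\nu(\sigma)$ lies in the smooth locus of $\CS\to C$ and is disjoint from the other marked sections. Hence $\CK\cdot\nu^*\bar\sigma=0$ by adjunction. Also $\bar\sigma^2\geq\sigma^2=-\rho$. The class $\CK-m\nu^*\bar\sigma$ has degree zero on fibers, so its square is at most $0$ by the Hodge index theorem. Therefore
\begin{equation}\label{hodge}
\CK^2\leq-m^2\bar\sigma^2\leq m^2\rho.
\end{equation}

\noindent\emph{Step 3: a lower bound.}
The relative forms $dz/z$ and $dz/(z-1)$ are global sections of $\omega_{\CS/C}(\Sigma)$. Since $\CS$ is normal, it suffices to check this in codimension one. On the generic fiber it is clear. At the generic point of a component of a closed fiber, $\CS\to C$ is smooth and $t$ is a uniformizer. There each of $z$ and $z-1$ is a power of $t$ times a unit, so its relative logarithmic differential is regular.

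The ratio of the two sections is $(z-1)/z$. Hence $\CK\sim G+E$ on $\CW$, where $G=z^*\CO(1)$ is nef with $G^2=0$, and $E\geq0$ is the common part of their zero divisors. For each branch point $\xi\neq0,1,\infty$, choose a ramification point $R_\xi$ above it. Both forms vanish at $R_\xi$, so $E\geq\sum_\xi R_\xi$. Moreover $G\cdot R_\xi=h(\xi)$. As $\CK$ and $G$ are nef and $h(0)=h(1)=0$,
$$\CK^2\geq\CK\cdot G=E\cdot G\geq\sum_\xi h(\xi).$$
Together with \eqref{hodge}, this proves the proposition.
\end{proof}

\subsection{Comparison}\label{sec comparison}

Let $U$ be an affine $k$-variety and $\CV\to U\times\Af^r$ a finite $k$-morphism. Assume that it is \'etale outside the zero set of a polynomial
$$\theta=\sum_{|\nu|\leq d}\theta_\nu s^\nu\in\CO(U)[s_1,\dots,s_r]$$
in which $s_1^d$ has coefficient $1$. Let $\Phi=[\theta_\nu]:U\to\PP^\ell$ be the morphism given by the coefficients, and let $Y$ be the closure of its image. Write $X_\nu$ for the coordinates of $\PP^\ell$.

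Let $C$ be a smooth projective curve over $k$, let $x\in U(k(C))$, and let $b\in\Omega^r$. Put
$$F=\Omega(C),\qquad\gamma=\Phi\circ x:C\to Y,\qquad\lambda=\sum_\nu b^\nu X_\nu.$$
Let $\Gamma^\circ\to\Af^1_F$ and $\theta_F\in F[z]$ be the pull-backs of $\CV$ and $\theta$ under
$$z\longmapsto(x,\,b_1+z,\,b_2,\dots,b_r).$$

\begin{pro}\label{compare}
Assume the following.
\begin{enumerate}[(1)]
\item The data $Y,\lambda,\gamma,n,q$ satisfy the hypotheses of Proposition \ref{upper}.
\item $\Gamma^\circ$ is a smooth geometrically integral curve of degree $e$ over $\Af^1_F$. The $d$ roots of $\theta_F$ are distinct, and all of them are branch points.
\item $\Gamma^\circ$ has an $F$-point $\sigma$ above $z=0$.
\end{enumerate}
Then $q\leq\ell n\,e^2(d+2)^2$.
\end{pro}

\begin{proof}
By (1), $\gamma$ is non-constant, so $h=\deg\gamma^*\CO(1)$ is positive. Up to a common factor, the coefficients of $\theta_F$ are sections $\gamma^*\lambda_0,\dots,\gamma^*\lambda_d$, where the $\lambda_j$ are linear forms over $\Omega$ with $\lambda_0=\lambda$ and $\lambda_d=X_{(d,0,\dots,0)}$. The first section vanishes at no point of $C(k)$, and the last vanishes only at points of $C(k)$. So these sections have no common zero, and the coefficient vector of $\theta_F$ has projective height $h$. By Gauss's lemma,
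\begin{equation}\label{gauss}
\sum_{\theta_F(\xi)=0}h(\xi)=h.
\end{equation}
Since $\theta_F(0)\neq0$, the point $\sigma$ is a simple zero of $z$.

Fix $v\in C(\Omega)$ with uniformizer $t$. \emph{The integer $\mu_v$ is admissible at $v$.} Indeed, scale $\theta_F$ so that its coefficients are regular at $v$ and do not all vanish there. Its constant term then has order $\mu_v$, so $\theta_F(t^{\mu_v}u)$ is $t^{\mu_v}$ times a unit of $\Omega[[t,u]]$. Thus the pull-back of $\Gamma^\circ$ to $\Omega[[t,u]][1/t]$ is finite \'etale. By Abhyankar's lemma, its component through $\sigma$ is obtained by adjoining some $t^{1/a}$. As $\sigma$ is rational over $\Omega((t))$, we have $a=1$.

\emph{If $\mu_v=1$, then $0$ is admissible at $v$.} In this case $v\notin C(k)$, so $x$ is regular at $v$. We may therefore pull $\CV$ back to a finite scheme over $\Omega[[t,z]]$. It is \'etale outside $\theta_F=0$, and $(\theta_F,z)$ is a regular system of parameters. Over $\theta_F\neq0$, the component through $\sigma$ is obtained by adjoining some $\theta_F^{1/a}$. Setting $z=0$ shows again that $a=1$, because $\theta_F(0)$ is a uniformizer of $\Omega((t))$. The resulting section over $\Omega[[t,z]][1/\theta_F]$ extends to $\Omega[[t,z]]$, by finiteness and normality. Inverting $t$ proves the assertion.

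Now take $r_v=\mu_v$ if $\mu_v\geq2$, and $r_v=0$ otherwise. The smooth completion of $\Gamma^\circ$ has at most $d+1$ branch points over $\PP^1$, so $2g-2\leq(d-1)e$ by Riemann--Hurwitz. By \eqref{gauss} and Propositions \ref{lower} and \ref{upper},
$$h\leq e^2(d+2)^2\sum_{\mu_v\geq2}\mu_v\leq e^2(d+2)^2\,\frac{\ell n}{q}\,h.$$
Divide by $h$.
\end{proof}

Condition (1) allows $q$ to grow like $n^2$, while the conclusion is linear in $n$. This will be our contradiction.

\section{Constant subvarieties of finite covers}\label{sec covers}

In this section we prove Theorem \ref{general}.

\subsection{A criterion by function fields}

\begin{lem}\label{criterion}
Let $\pi:X\to\PP^N_\Omega$ be finite, and let $Z\subset X$ be a closed subvariety. Then $Z$ is $\pi$-constant if and only if $\pi(Z)=M_\Omega$ for a $k$-variety $M\subset\PP^N_k$ and $\Omega(Z)$ embeds over $\Omega(M)$ in the compositum $\Omega\cdot\ol{k(M)}$.

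In that case the normalization of $Z$ is $T_\Omega$ for a finite $k$-morphism $T\to M$, compatibly with $\pi$. The image of $T(k)$ in $Z$ is $Z\cap\pi^{-1}(\PP^N(k))$.
\end{lem}

\begin{proof}
Let $\varphi:T'_\Omega\to Z$ be surjective with $\pi\circ\varphi$ defined over $k$. Let $T'\to T''\to M$ be the Stein factorization of $\pi\circ\varphi$ onto its image. As $\pi$ is finite, $\varphi$ factors through $T''_\Omega$. So $\Omega(Z)\subset\Omega(T'')\subset\Omega\cdot\ol{k(M)}$.

Conversely, the Galois group of $\Omega\cdot\ol{k(M)}$ over $\Omega(M)$ is that of $\ol{k(M)}$ over $k(M)$. A finite subextension $\Omega(Z)$ is therefore $\Omega(T)$, where $T$ is the normalization of $M$ in a finite extension of $k(M)$. Since $T_\Omega$ is normal, it is the normalization of $Z$. Finally, the fibers of $T\to M$ over $k$-points consist of $k$-points.
\end{proof}

\subsection{The degree bound}

Suppose that Theorem \ref{general} fails for some $N,d_0$. For each $i\geq1$ we then have fields $k_i\subset\Omega_i$, a closed set $X_i$ as in the theorem, and a $\pi$-constant subvariety $Z_i\subset X_i$ which lies in no $\pi$-constant subvariety of $X_i$ of degree at most $i$. In particular $\dim Z_i\geq1$.

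\subsubsection*{Passing to a limit}

Fix a non-principal ultrafilter on the set of indices. ``Almost all $i$'' refers to this ultrafilter. Let $k\subset\Omega$ be the ultraproducts of the $k_i\subset\Omega_i$. They are algebraically closed of characteristic $0$.

A finite diagram of $k$-schemes of finite type is defined over a finitely generated $\QQ$-subalgebra of $k$. Choosing representatives of the generators maps this algebra to $k_i$ for almost all $i$, and any given nonzero element has nonzero image for almost all $i$. So the diagram has \emph{specializations} over the $k_i$, which we denote by a subscript $i$. A geometric property which is constructible in families \cite[\S9]{EGA} holds for the diagram if and only if it holds for almost all specializations. The same applies over $\Omega$. Finitely many elements of $\Omega$ which are linearly independent over $k$ have representatives which are linearly independent over $k_i$ for almost all $i$.

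Let $V\subset(\PP^N\times\PP^N)_\Omega$ be the smallest closed subset with $Z_i\subset V_i$ for almost all $i$. It exists by noetherianity, and it is irreducible because the $Z_i$ are. The $X_i$ are cut out by boundedly many equations of bounded degree, so they are the specializations of one closed subset. Hence $V_i\subset X_i$ for almost all $i$, and $\pi$ is finite on $V$.

Similarly, let $M\subset\PP^N_k$ be the smallest closed subset with $\pi(Z_i)\subset(M_i)_{\Omega_i}$ for almost all $i$. It is irreducible, and $\pi(V)\subset M_\Omega$.

We will show that $V$ is $\pi$-constant. Specializing a surjection $T_\Omega\to V$ then shows that $V_i$ is a $\pi$-constant variety of degree $\deg V$ for almost all $i$. This contradicts the choice of $Z_i$.

\subsubsection*{Generic curves}

Choose surjections $(T_i)_{\Omega_i}\to Z_i$ showing that the $Z_i$ are $\pi$-constant. Take an irreducible curve through sufficiently many general $k_i$-points of $T_i$, and let $C_i$ be its normalization. We get a morphism $\varphi_i:(C_i)_{\Omega_i}\to Z_i$ such that $\pi\circ\varphi_i$ is defined over $k_i$. We may arrange that every form of degree at most $i$ vanishing on the image of $\pi\circ\varphi_i$ vanishes on $\pi(Z_i)$.

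\begin{lem}\label{generic}
We have $\pi(V)=M_\Omega$. If $W\subsetneq V$ is closed, then the image of $\varphi_i$ is not contained in $W_i$ for almost all $i$.
\end{lem}

\begin{proof}
Let $G$ be a form on $\PP^N_\Omega$ whose specialization vanishes on the image of $\pi\circ\varphi_i$ for almost all $i$. Write $G=\sum_ja_jG_j$, with the $a_j\in\Omega$ linearly independent over $k$ and the $G_j$ defined over $k$. Since $\pi\circ\varphi_i$ is defined over $k_i$, each $G_{j,i}$ vanishes on its image for almost all $i$, and hence on $\pi(Z_i)$. By minimality of $M$, each $G_j$ vanishes on $M$. So $G$ vanishes on $M_\Omega$.

Applied to the equations of $\pi(V)$, this proves the first assertion. As $\pi$ is finite, $\pi(W)\neq M_\Omega$, and the equations of $\pi(W)$ give the second.
\end{proof}

Put $F_i=\Omega_i(C_i)$. Let $R\subset\Omega(V)$ be a finitely generated $k$-subalgebra. It defines a morphism from a dense open subset of $V$ to $(\Spec R)_\Omega$. By the lemma, we can compose its specialization with $\varphi_i$ at the generic point of the curve. We obtain:
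\begin{itemize}
\item[$(*)$] For almost all $i$, the map $\varphi_i$ determines an $F_i$-point of $(\Spec R)_i$. Any given nonzero element of $R$ is nonzero at this point for almost all $i$.
\end{itemize}

\subsubsection*{A cover with moving branch divisor}

Assume that $V$ is not $\pi$-constant. By Lemma \ref{criterion} there is $w\in\Omega(V)$ which does not lie in $\Omega\cdot\ol{k(M)}$; all fields here are taken inside an algebraic closure of $\Omega(V)$. Choose $s_1,\dots,s_r\in\Omega$, algebraically independent over $k$, such that $w$ is algebraic over $k(M)(s)$. They remain algebraically independent over $k(M)$.

Put $E=k(M)(s,w)$, and let $k'$ be the algebraic closure of $k(M)$ in $E$. The normalization of $\Af^r_{k'}$ in $E$ is geometrically integral over $k'$. By purity, its branch locus is the zero set of a squarefree polynomial $\theta\in k'[s]$.

This polynomial is not proportional to an element of $k[s]$. Suppose otherwise. In characteristic $0$, the finite \'etale covers of $\Af^r_k\setminus\{\theta=0\}$ do not change under extension of the algebraically closed ground field \cite[XIII, Prop.~4.6]{SGA1}. So $E\cdot\ol{k(M)}$ would be generated over $\ol{k(M)}$ by elements algebraic over $k(s)$. These lie in $\Omega$, contrary to the choice of $w$. In particular $r\geq1$.

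Make a general $k$-linear change of the $s_j$ and rescale $\theta$. We may then assume that $s_1^d$ has coefficient $1$ in $\theta$, where $d=\deg\theta$. By Bertini's irreducibility theorem \cite[Thm.~6.3]{Jou}, we may also assume that the cover is geometrically integral over the generic line parallel to the $s_1$-axis.

Choose an affine $k$-variety $U$ with function field $k'$ such that $\theta\in\CO(U)[s]$. Let $\CV$ be the normalization of $U\times\Af^r$ in $E$, and let $e=[E:k'(s)]$. After shrinking $U$, the map $\CV\to U\times\Af^r$ is \'etale outside $\theta=0$. Define $\Phi$ and $Y\subset\PP^\ell$ as in \S\ref{sec comparison}. Since $\theta\notin k[s]$, we have $y=\dim Y\geq1$. Fix integers $n,q$ with
\begin{equation}\label{choice}
\ell n\,e^2(d+2)^2<q<\frac{(n+1)^2}{y!\,\deg Y}.
\end{equation}

\subsubsection*{The contradiction}

Apply $(*)$ to $R=\CO(\CV)\subset\Omega(V)$. It gives points $\sigma_i\in\CV_i(F_i)$. Write $(x_i,b_i)$ for their images in $U_i\times\Af^r$. The $b_i\in\Omega_i^r$ are representatives of $s$. Each generator of $\CO(U)$ is algebraic over $k(M)$, so its value at $x_i$ is algebraic over $k_i(C_i)$ and therefore lies in $k_i(C_i)$. Thus $x_i\in U_i(k_i(C_i))$.

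We check the hypotheses of Proposition \ref{compare} for almost all $i$. The point $\sigma_i$ gives (3).

The generic fiber of $\CV\to U\times\Af^{r-1}$ is a smooth geometrically integral curve. On it, $s_1$ has degree $e$ and is branched at each of the $d$ distinct roots of $\theta$. These properties hold over a dense open subset of $U\times\Af^{r-1}$. By $(*)$, the point $(x_i,b_{i,2},\dots,b_{i,r})$ lies in its specialization. This gives (2).

It remains to check (1). The monomials $s^\nu$ are linearly independent over $k$, so the $b_i^\nu$ with $|\nu|\leq d$ are linearly independent over $k_i$.

The divisor $\sum_\nu s^\nu X_\nu=0$ in $Y\times\Af^r$ contains no fiber over $Y$, so each of its components dominates $Y$. It is generically reduced because $\theta$ is squarefree over $k(Y)\subset k'$. Its geometric generic fiber over $\Af^r$ is then generically reduced as well. This fiber is the hyperplane section of $Y_\Omega$ defined by $s$, and its specializations are those defined by the $b_i$.

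Finally, suppose that for almost all $i$ some form of degree $n$ over $k_i$ vanishes at $\Phi_i(x_i)$ but not on $Y_i$. These forms represent a form over $k$ which does not vanish on $Y$. Its pull-back is a nonzero element of $\CO(U)$ vanishing at almost all $x_i$, contrary to $(*)$. This proves (1).

Proposition \ref{compare} now contradicts \eqref{choice}. Hence $V$ is $\pi$-constant, and Theorem \ref{general} is proved. \qed

\section{Covers of abelian varieties}

We return to a finitely generated extension $K/k$ with algebraic closure $\Omega$, and prove Theorems \ref{main} and \ref{bounded} and Corollary \ref{double}.

\subsection{Constant subvarieties}\label{sec abelian}

Let $f:X\to A$ be a finite morphism to an abelian variety over $K$. Let $A_0$ be the $\Omega/k$-trace of $A_\Omega$. In characteristic $0$, $(A_0)_\Omega$ is an abelian subvariety of $A_\Omega$. Enlarging $N$ if necessary, assume that both $X$ and $A_0$ are embedded in $\PP^N$, the latter over $k$. For $a\in A(\Omega)$ put
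$$X_a=f^{-1}((A_0)_\Omega+a),\qquad\pi_a=f-a:X_a\longrightarrow(A_0)_\Omega\subset\PP^N_\Omega.$$
We view $X_a$ in $\PP^N\times\PP^N$ through $(\pi_a,\mathrm{id})$. These closed sets are the fibers of a family of finite type over $A$, so their degrees are bounded by some $d_0$. Put $\delta=\delta(N,d_0)$. The degree in $X$ of a subvariety of $X_a$ is at most its Segre degree.

\subsubsection*{Proof of Theorem \ref{bounded}(1)}

Resolving singularities does not change $\varphi(T(k))$, so assume that $T$ is smooth. Fix $t_0\in T(k)$ and put $a=f(\varphi(t_0))$. The map $f\circ\varphi-a$ factors through the Albanese variety of $T$. By the universal property of the trace, it comes from a $k$-morphism $T\to A_0$ (cf.\ \cite[Lem.~4.8]{XY}). So $\varphi(T_\Omega)$ is a $\pi_a$-constant subvariety of $X_a$.

By Theorem \ref{general}, it lies in a $\pi_a$-constant subvariety $Z$ of Segre degree at most $\delta$. By Lemma \ref{criterion}, $Z$ is a constant subvariety with set of constant points $Z\cap\pi_a^{-1}(\PP^N(k))$. This set contains $\varphi(T(k))$. \qed

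\subsubsection*{Proof of Theorem \ref{bounded}(2)}

We have just seen that every constant curve lies in some $\pi_a$-constant subvariety $Z$ of Segre degree at most $\delta$. Let $T_\Omega$ be its normalization. Cut $T$ by the pull-backs of $\dim T-1$ general hyperplanes of $\PP^N_k$. The images in $Z$ of the components are $\pi_a$-constant curves of Segre degree at most $\delta$. Their union, as the hyperplanes vary, is dense in $Z$. By Lemma \ref{criterion}, their normalizations are defined over $k$. The genera of these normalizations are bounded in terms of $\delta$.

Thus $\Const(X)$ is the closure of the union of the images of non-constant maps $C_\Omega\to X_\Omega$ with $C$ defined over $k$, of bounded genus and bounded degree. Choose a smooth projective family of connected curves $\mathcal C\to P$, over a $k$-scheme of finite type, which contains all $k$-curves of these genera. The non-constant maps of the given bounded degree from fibers of $\mathcal C_\Omega$ to $X_\Omega$ form a scheme $\mathcal H\to P_\Omega$ of finite type.

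Let $Y_1,\dots,Y_m$ be the irreducible components of the closure of the set of points of $\mathcal H$ above $P(k)$. The closure of the image of $Y_j$ in $P_\Omega$ has dense $k$-points, so it is $(P_j)_\Omega$ for a $k$-variety $P_j$. The evaluation maps $\mathcal C\times_PY_j\to X_\Omega$ are the required families. \qed

\subsection{Rational points}

We use the following known results. The first is due to Xie--Yuan and Gao \cite{XY,XY2,Gao}, in the form stated in \cite[\S2]{Xie}. The second is \cite[Cor.~4.3]{XY}, and rests on work of Ueno, Kawamata and Yamanoi.

\begin{thm}\label{known}
Let $X$ be a geometrically integral projective variety over $K$ with a finite morphism to an abelian variety over $K$.
\begin{enumerate}[(1)]
\item There are finitely many projective $k$-varieties $T_j$ and birational $K$-maps $\rho_j$ from $(T_j)_K$ to closed subvarieties of $X$ with the following property. Each point of $X(K)\setminus\Sp(X)$ equals $\rho_j(t)$ for some $j$ and some $t\in T_j(k)$ at which $\rho_j$ is defined.
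\item $X$ is of general type if and only if $\Sp(X)\neq X_\Omega$.
\end{enumerate}
\end{thm}

\subsubsection*{Proof of Theorem \ref{bounded}(3) and (4)}

Apply Theorem \ref{known}(1) over $K'$, and replace each $T_j$ by a resolution. Then $\rho_j$ is a morphism, because a rational map from a smooth variety to an abelian variety is a morphism and $f$ is finite. So (3) follows from (1).

If $\dim T_j>0$, the image of $\rho_j$ lies in $\Const(X)$. The remaining $T_j$ give finitely many points. Hence $X(K')\setminus(\Sp(X)\cup\Const(X))$ is finite.

Conversely, let $E$ be a closed subset with $X(K')\setminus E$ finite for all $K'$. A constant curve has infinitely many points over some $K'$, so it lies in $E$. Every abelian variety over $\Omega$ has dense points over some $K'$, since each of its simple factors has a non-torsion $\Omega$-point \cite[Thm.~10.1]{FJ}. So $E$ contains $\Sp(X)$ as well. \qed

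\subsubsection*{Proof of Theorem \ref{main}}

All three properties in Conjecture \ref{conj} are birationally invariant. Replace $X$ by the normalization, in $K(X)$, of the closure of its image in the abelian variety. Then $X$ is finite over that abelian variety.

By Theorem \ref{bounded}(4), $X$ is pseudo-Mordellic exactly when both $\Sp(X)$ and $\Const(X)$ are proper subsets. By Theorem \ref{known}(2), the first condition says that $X$ is of general type. By Theorem \ref{bounded}(2), the second says that $X$ is not covered by constant curves. \qed

\subsection{Double covers}

We prove Corollary \ref{double}. Write $W=H^0(A_0,L^2)$, viewed as an affine space over $k$. As $L^2=H^{2n+2}$, every subscheme of length at most $2n+2$ imposes independent conditions on $W$.

Let $C\subset A_0$ be a curve over $k$, and let $S\subset C(k)$ be a finite set containing its singular points. Let $W_{C,S}\subset W$ be the set of sections $\theta$ such that, for some $a\in A_0$, the section $\theta(\cdot+a)$ either vanishes on $C$ or has no simple zero on $C\setminus S$. It is a constructible cone defined over $k$.

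\begin{lem}
The set $W_{C,S}$ is not dense in $W$.
\end{lem}

\begin{proof}
It suffices to show that, for fixed $a$, the sections in question have codimension at least $n+1$. The restriction of $W$ to $C+a$ has dimension at least $2n+2$. The restrictions which are zero, or which have at most $n$ distinct zeros, form a set of dimension at most $n+1$. Indeed, a nonzero restriction is determined up to a scalar by its divisor on the normalization of $C$.

In the remaining case, choose $n+1$ distinct zeros, of which $j$ lie outside $S$. These $j$ zeros are multiple. This imposes $n+1+j$ independent conditions, depending on $j$ parameters.
\end{proof}

Let $X$ be the double cover attached to $\theta$. As $\theta$ and $a$ vary, the sets $X_a$ of \S\ref{sec abelian} form a family of finite type over $k$. So Theorem \ref{general} gives a bound $\delta$ depending only on $(A_0,L)$.

Suppose that $X$ contains a constant curve. By \S\ref{sec abelian}, it contains a $\pi_a$-constant curve $Z$ of Segre degree at most $\delta$, for some $a$. Write $\pi_a(Z)=C_\Omega$. By Lemma \ref{criterion}, the map between the normalizations of $Z$ and $C_\Omega$ is defined over $k$. So either $\theta(\cdot+a)$ vanishes on $C$, or all of its zeros of odd order on the normalization of $C$ are $k$-points. Hence $\theta\in W_{C,S}(\Omega)$, with $\deg C$ and $\#S$ bounded in terms of $(A_0,L)$.

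The sets $W_{C,S}$ with these bounds are fibers of one constructible family. By the lemma and noetherian induction, each is contained in the zero set of a nonzero form over $k$ whose degree is at most some fixed $\Delta$. Under the hypothesis of the corollary, $X$ therefore has no constant curve.

It follows that $X$ is geometrically integral, since otherwise it would contain a copy of $(A_0)_\Omega$. It also follows that $\Sp(X)$ is empty. Indeed, a non-constant rational map from an abelian variety to $X_\Omega$ is a morphism. It factors through an abelian variety isogenous to a subvariety of $(A_0)_\Omega$, and such an abelian variety is defined over $k$. Theorem \ref{bounded}(4) finishes the proof. \qed

\section{Unbounded degrees on a hyperbolic threefold}

We end with the proof of Theorem \ref{counter}. Here $k=\CC$ and $\Omega=\ol{\CC(t)}$.

\subsection{The construction}

Let $Q$ be a quaternion algebra over $F=\QQ(\sqrt2)$ which is split at exactly one real place. Give $V=Q\oplus F$ the quadratic form $q(\alpha,x)=\mathrm{Nrd}(\alpha)+x^2$. Its signatures are $(3,2)$ and $(5,0)$. Let $V_\RR$ be the completion at the first place, and let $\mathcal D$ be the three-dimensional bounded symmetric domain of $\mathrm{SO}(V_\RR)$. Let $\Lambda\subset\mathrm{SO}(V)$ be a torsion-free arithmetic subgroup contained in $\mathrm{SO}(V_\RR)^\circ$. As $q$ is anisotropic, $Y=\Lambda\backslash\mathcal D$ is a smooth projective threefold. It is hyperbolic because $\mathcal D$ is bounded.

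Let $v\in V$ satisfy $q(v)=1$. By Witt's theorem, $v^\perp\simeq Q$. Left and right multiplication give commuting subgroups $G_1(v),G_2(v)\simeq\mathrm{SL}_2(\RR)$ of $\mathrm{SO}(V_\RR)$. They act on a totally geodesic submanifold $\HH\times\HH\subset\mathcal D$, each through one factor. The fixed space of either group is $\RR v$. Since $v^\perp_\RR\simeq\RR^2\otimes\RR^2$, the centralizer of $G_2(v)$ in $\mathrm{SO}(V_\RR)$ is $G_1(v)$.

The group $\Lambda$ meets each $G_j(v)$ in a cocompact lattice. We obtain compact curves $C_v,B_v$ and a finite morphism
$$\psi_v:C_v\times B_v\longrightarrow Y.$$
Embed $\CC(B_v)$ in $\Omega$ over $\CC$. Then $\psi_v$ gives a morphism $\varphi_v:(C_v)_\Omega\to Y_\Omega$. Let $Z_v$ be its image.

\subsection{Maximality and degrees}

\begin{lem}
If $\varphi_v(C_v(\CC))$ consists of constant points of a constant subvariety $Z\subset Y_\Omega$, then $Z=Z_v$.
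\end{lem}

\begin{proof}
Let $T$ be a resolution of the constant model of $Z$. The map $T_\Omega\to Z$ spreads out to a rational map $\Psi:T\times B\dashrightarrow Y$, for a smooth finite cover $B$ of $B_v$. It is a morphism because $Y$ contains no rational curve. Fix $c\in C_v(\CC)$. By assumption $\Psi(t_0,\cdot)=\psi_v(c,\cdot)$ on $B$ for some $t_0\in T(\CC)$.

Lift $\Psi$ to a map $\widetilde\Psi$ of universal covers, compatibly with this equality. The image of $\pi_1(B)$ in $\Lambda$ is a lattice in $G_2(v)$, so it is Zariski dense there. The image of $\pi_1(T)$ commutes with it, and therefore lies in $G_1(v)$.

Fix $\tilde b\in\widetilde B$, with image $\tau\in\HH$. The distance from $\widetilde\Psi(\cdot,\tilde b)$ to $\HH\times\{\tau\}$ is invariant under $\pi_1(T)$. It is continuous and plurisubharmonic, because the distance to a complete totally geodesic submanifold of $\mathcal D$ is convex. As $T$ is compact, this distance is constant. It vanishes at $t_0$. Thus $\Psi(T\times\{b\})\subset\psi_v(C_v\times\{b\})$ for all $b$, and $Z\subset Z_v$. The opposite inclusion is clear.
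\end{proof}

If Theorem \ref{bounded}(1) held for $Y_{\CC(t)}$, the curves $Z_v$ would have bounded degree. So would the curves $\psi_v(C_v\times\{b\})$ for general $b$. Their normalizations, with their maps to $Y$, would lie in finitely many algebraic families. The images of their fundamental groups would then fall into finitely many conjugacy classes in $\Lambda$.

Such an image contains a lattice of $G_1(v)$ with finite index. It therefore determines $G_1(v)$, and hence $\pm v$. So the vectors with $q(v)=1$ would form finitely many $\Lambda$-orbits. This is impossible, because $\Lambda$ preserves a lattice in $V$, while the vectors
$$\left(\frac{1-a^2}{1+a^2}\cdot1_Q,\ \frac{2a}{1+a^2}\right),\qquad a\in\ZZ,$$
have $q=1$ and unbounded denominators. This proves Theorem \ref{counter}. \qed

\end{document}
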